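\documentclass[reqno]{amsart}

\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\def\R{\mathbb R}
\def\A{\mathcal A}
\def\Cs{\mathcal C}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\Rem{\mathcal R}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\Ext{\mathfrak E}
\def\q{\mathbf q}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}

\begin{document}

\title[The fully nonlinear thin obstacle problem]{Higher regularity of the free boundary in the fully nonlinear thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a convex uniformly elliptic operator that is smooth at infinity, for instance homogeneous of degree one and smooth away from the origin. Let $u$ solve the thin obstacle problem for $F$ with a smooth obstacle. It is shown that the free boundary is $C^\infty$ near every regular point, and real analytic there if the data are analytic. The regularity previously known was $C^{1,\alpha}$. The linearized equation is a wedge equation whose edge is the free boundary and whose indicial roots vary along it. The proof recovers the slope of the free boundary as a trace in a H\"older space of variable order.
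\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that the regular part of the free boundary in the fully nonlinear thin obstacle problem is smooth, and analytic for analytic data, provided the operator is smooth at infinity.

Let $B_1$ be the unit ball of $\R^n$, $n\geq3$, and $B_1'=B_1\cap\{x_n=0\}$. Given a convex uniformly elliptic operator $F$ and an obstacle $\varphi$ on $B_1'$, the problem is
\begin{equation}\label{Problem}
\begin{gathered}
F(D^2u)\leq0\text{ in }B_1,\qquad u\geq\varphi\text{ on }B_1',\\
F(D^2u)=0\text{ in }B_1\setminus\Lambda,\quad\text{where }\Lambda=\{x\in B_1':u(x)=\varphi(x)\}.
\end{gathered}
\end{equation}
The free boundary $\Gamma$ is the boundary of $\Lambda$ relative to $B_1'$. A point $z\in\Gamma$ is \emph{regular} if
\begin{equation}\label{Regular}
\limsup_{s\to0}\,s^{-1-\mu}\sup_{B_s'(z)}(u-\varphi)>0\quad\text{for some }\mu\in(0,1).
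\end{equation}

For the Laplacian the theory of regular points is complete. Athanasopoulos, Caffarelli and Salsa \cite{ACS} proved that $\Gamma$ is $C^{1,\alpha}$ near them. For the zero obstacle, Koch, Petrosyan and Shi \cite{KPS} proved analyticity and De Silva and Savin \cite{DS16} proved smoothness by another method. General obstacles, linear operators with variable coefficients and the fractional Laplacian are treated in \cite{JN,KRS}, and symmetric stable operators in \cite{AR,BRW}. In all these works the solution leaves the obstacle with the same exponent at every regular point. The hodograph transforms and the expansions used there are built on that exponent.

For fully nonlinear $F$, Milakis and Silvestre \cite{MS} and Fern\'andez-Real \cite{FR} proved that solutions are $C^{1,\alpha}$ on each side of the hyperplane. Ros-Oton and Serra \cite{RS} proved that the regular set is open and of class $C^1$. Ros-Oton and Torres-Latorre \cite{RT} improved this to $C^{1,\alpha}$. To our knowledge no further regularity has been established. This is in contrast with obstacles defined on all of $B_1$, where higher regularity goes back to Kinderlehrer and Nirenberg \cite{KN}.

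The difficulty is that $D^2u$ is unbounded at a regular point, so the nonlinearity survives blow-up. The exponent with which $u$ leaves the obstacle is then determined by $F$ and by the normal to $\Gamma$. Thus the linearized equation is a wedge equation with edge $\Gamma$ whose indicial roots vary along the edge, and they depend on the very slope whose regularity is in question.

Krainer and Mendoza \cite{KM} showed how to handle varying roots for linear operators with a smooth edge. They describe the Friedrichs domain of a second order elliptic wedge operator by a trace map onto a Sobolev space whose order changes from point to point with the roots. The trace map is split by an extension operator that smooths the data at the scale of the distance to the edge, and the resulting operator matrix is inverted for large values of a parameter. We carry this scheme over to \eqref{Problem}. Their theorems do not apply directly, because our edge is not known to be smooth. We therefore rebuild the scheme in H\"older spaces, using the maximum principle.

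Several other ideas are borrowed. Reading the slope of a free boundary from a quotient of derivatives is classical. The equation for that quotient is used for higher regularity in \cite{BRW,Zh}. The first step in the proof of Proposition~\ref{Start} follows \cite{ACS,DS20}. Deducing analyticity from the implicit function theorem and a family of translations is due to Angenent \cite{An}, and was applied to thin obstacles in \cite{KRS}.

\section{Overview}

Write $x=(x',x_n)=(y,t,x_n)$ with $y\in\R^{n-2}$, regard $\varphi$ as independent of $x_n$, and let $v=u-\varphi$. Near a regular point, $\Lambda=\{x_n=0,\ t\leq g(y)\}$. Put
\begin{equation*}
V=\partial_tv,\qquad W=\nabla_yv,\qquad Q=W/V,\qquad r=\dist(\cdot,\Gamma).
\end{equation*}
The blow-up of $V$ at $z\in\Gamma$ turns out to be unique, hence homogeneous of some degree $\beta(z)$. This is the relevant indicial root. As an illustration, which is not used below, take
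\begin{equation*}
F(M)=\tr M+\delta\bigl(|M|^2+|Me_1|^2\bigr)^{1/2}
\end{equation*}
with $\delta>0$ small. A formal expansion gives $\beta=\frac12+\frac{\delta}{3\pi}(2+\nu_1^2)^{1/2}+O(\delta^2)$, where $\nu$ is the unit normal to $\Gamma$ in the hyperplane.

We never compute $\beta$. The solution itself supplies the weight $\V\asymp r|\nabla V|$, which plays the role of $r^{\beta(y)}$. For small $\eps>0$ we work with a space $X_\eps$ of functions $q$ satisfying $r|\nabla q|\leq C\V^\eps$. Such a function has a trace $\gamma q$ on $\Gamma$, whose H\"older order is roughly $\eps\beta(y)$. The products $Vq$ take the place of the Friedrichs domain in \cite{KM}. The quotient $Q$ belongs to $X_\eps$, and $\gamma Q=-\nabla g$.

To prove that $g$ is analytic we slide $\Gamma$ along itself by a small vector $a\in\R^{n-2}$. An extension operator turns this motion into a homeomorphism $\Phi_a$ of the slit domain. The ratio $V\circ\Phi_a/V$ behaves like $r^{\beta(y+a)-\beta(y)}$, so it need not be bounded, however small $a$ is. We therefore take as unknowns
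\begin{equation}\label{Unknowns}
\psi_a=\log\frac{V\circ\Phi_a}{V},\qquad p_a=Q\circ\Phi_a-Q.
\end{equation}
The function $\psi_a$ may grow like $\log(1/r)$, but $r\nabla\psi_a$ is bounded. It belongs to the endpoint $X_0$ of our scale.

Two facts make this choice work. First, $F$ is homogeneous at infinity, so up to terms that decay at the edge the equations involve $\psi$ only through its derivatives. They therefore define an analytic map on $X_0\times X_\eps$. Second, the linear theory remains valid at the endpoint $\eps=0$. On a ball of small radius $\sigma$ the linearized system is nearly triangular, and $1/\sigma$ serves as the large parameter. The implicit function theorem then shows that $p_a$ depends analytically on $a$, and $\gamma p_a(0)=\nabla g(0)-\nabla g(a)$.

The first estimates and the function spaces are in Section~\ref{sec-Assumptions}. The theorems are proved in Section~\ref{sec-Main}, from the results of Sections~\ref{sec-Green} and~\ref{sec-Extension}.

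\section{Standing assumptions}\label{sec-Assumptions}

Let $\M^\pm$ be the Pucci operators for fixed ellipticity constants. We assume:
\begin{enumerate}[\quad(i)]
\item $F$ is convex, $F(0)=0$, and $\M^-(M-N)\leq F(M)-F(N)\leq\M^+(M-N)$ for all symmetric $M,N$;
\item $F$ is \emph{smooth at infinity}: the function $\F(M,\omega)=\omega F(M/\omega)$, $\omega>0$, extends to a $C^\infty$ function on a neighborhood of $\{(M,0):M\neq0\}$;
\item $\varphi\in C^\infty(B_1')$, and $u\in C(B_1)$ is a viscosity solution of \eqref{Problem};
\item $0$ is a regular point, and $\Lambda=\{x_n=0,\ t\leq g(y)\}$ near $0$, where $g$ is Lipschitz and $g(0)=0$.
\end{enumerate}
By the \emph{analytic case} we mean that $\varphi$ and the extension in (ii) are real analytic. The symbol $C^*$ stands for $C^\infty$ in general and for real analytic in the analytic case.

Condition (ii) is a smoothness assumption on $F$ at large matrices, which are the only ones that occur near a regular point. It holds if $F$ is homogeneous of degree one and smooth off the origin. It also holds for operators such as $\tr M+\frac12((1+|M|^2)^{1/2}-1)$. It fails for the Pucci operators, about which we claim nothing.

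We use two known results on \eqref{Problem}. Both need only (i) and (iii).

\begin{theorem}[\cite{FR}, see also \cite{MS}]\label{KnownA}
Locally in $B_1$, $u$ is $C^{1,\alpha}$ up to $B_1'$ from either side, and $\partial_{\tau\tau}u\geq-C$ for all unit vectors $\tau\perp e_n$.
\end{theorem}

\begin{theorem}[\cite{RS}]\label{KnownB}
The regular points form an open subset of $\Gamma$. Near each of them, after a rotation of $\R^{n-1}$, $\Lambda$ is the subgraph of a $C^1$ function.
\end{theorem}

We write $w\in S(K)$ if $\M^-(D^2w)\leq K$ and $\M^+(D^2w)\geq-K$ in the viscosity sense. For this class we use the Harnack inequality, the weak Harnack inequality and the local maximum principle \cite[Chapter 4]{CC}. We also use the two standard barrier estimates in a half ball $B_s^+$. If $w\geq0$ and $x^0\in B^+_{3s/4}$ has $x^0_n\geq\eta s$, then Hopf's lemma gives
\begin{equation}\label{Hopf}
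w\geq\bigl(c_\eta w(x^0)/s-CKs\bigr)x_n\quad\text{in }B^+_{s/2}.
\end{equation}
If $w=0$ on $B_s'$, then $|w|\leq C(\sup|w|/s+Ks)x_n$ in $B^+_{s/2}$. All these estimates persist when a drift of size $O(1/s)$ is added to the equation.

The two sides of $\Lambda\setminus\Gamma$ are called the \emph{faces}. For $x\notin\Lambda$, let $\U_x$ and $\U_x^*$ be the components containing $x$ of $B_{r(x)/4}(x)\setminus\Lambda$ and $B_{r(x)/2}(x)\setminus\Lambda$. Each is a ball, or a ball cut by a face. Let $e_t=e_{n-1}$, let $\nabla'$ be the gradient in $x'$, and put
\begin{equation*}
d=\dist(\cdot,\Lambda),\qquad m=|\nabla V|,\qquad V_z(s)=V(z+se_t)\quad(z\in\Gamma).
\end{equation*}
Constants $c,C>0$ may depend on $u$ and on the data, but never on the point or the scale. We write $\asymp$ for two-sided bounds.

\begin{proposition}\label{Start}
There are $\rho_0>0$ and $\kappa\in(0,1)$ such that the following holds in $B_{\rho_0}\setminus\Lambda$.
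\begin{enumerate}[(a)]
\item $V\asymp md$, $|W|\leq CV$, and $m\geq cr^{-\kappa}$.
\item $v$ is smooth up to each face, and $|D^{k+2}v|\leq C_kmr^{-k}$ for all $k\geq0$.
\item If $z\in\Gamma\cap B_{\rho_0}$ and $s\leq\rho_0$, then
\begin{equation*}
c\,(r/s)V_z(s)\leq rm\leq C(r/s)^\kappa V_z(s)\quad\text{in }B_s(z).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau\perp e_n$ with $|\tau|\leq2$, the function $\partial_\tau v$ is continuous and vanishes on $\Lambda$, by Theorem~\ref{KnownA}. Taking difference quotients shows that it lies in $S(K)$ off $\Lambda$, where $K$ depends on the $C^3$ norm of $\varphi$.

\emph{Step 1: two auxiliary estimates.} Let $z\in\Gamma$, and let $w\in C(B_s(z))$ vanish on $\Lambda$ and belong to $S(K)$ off $\Lambda$. If $w\geq-\delta$, then
\begin{equation}\label{Carleson}
\sup_{B_{s/2}(z)}w\leq C\bigl(w(z+\tfrac s2e_t)+\delta+Ks^2\bigr).
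\end{equation}
Indeed, Harnack chains around the edge bound $w+\delta$ in $B_{3s/4}(z)$ by $(s/|x_n|)^N$ times the right side, for some $N$. This bounds the $L^{1/(2N)}$ average of $w^+$. Since $w^+$ is a subsolution in the whole ball, the local maximum principle gives \eqref{Carleson}.

Next, there is a small $\eta_0>0$ with the following property:
\begin{equation}\label{Positivity}
\begin{gathered}
\text{if }w\geq1\text{ where }|x_n|\geq\eta_0s,\quad w\geq-\eta_0^2,\quad Ks^2\leq\eta_0^2,\\
\text{then }w\geq0\text{ in }B_{s/2}(z).
\end{gathered}
\end{equation}
To see this, take $s=1$ and $x^0\in B_{1/2}(z)$ with $|x^0_n|<\eta_0$. Let $P=|x'-x^{0\prime}|^2-Nx_n^2$, with $N$ so large that $\M^+(D^2P)\leq-1$. Then $w+P$ is a supersolution off $\Lambda$ in the cylinder $\{|x'-x^{0\prime}|<1/4,\ |x_n|<\eta_0\}$. It is nonnegative on $\Lambda$ and, if $\eta_0$ is small, on the boundary of the cylinder. Hence $w(x^0)\geq-P(x^0)\geq0$.

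\emph{Step 2: positivity.} Let $\mu$ be as in \eqref{Regular} and fix $\mu'\in(\mu,1)$. Semiconvexity and (iv) give $V\geq-C|x|$ on the hyperplane. For large $N$, the function $|x|^{\mu'}+N|x_n|^{\mu'}$ satisfies $\M^+(D^2\cdot)\leq-1$ in each half ball. Comparison with it gives $V\geq-C|x|^{\mu'}$ near $0$.

Since $v(y,t,0)=\int_{g(y)}^tV$, there are arbitrarily small $s$ with $\sup_{B_{s/2}}V\geq cs^\mu$. For these $s$, \eqref{Carleson} and the Harnack inequality for $V+Cs^{\mu'}$ give $V\geq c's^\mu$ in $B_{s/2}\cap\{|x_n|\geq\eta_0s/2\}$. Fix such an $s$ so small that $2V/(c's^\mu)$ satisfies the hypotheses of \eqref{Positivity} in $B_{s/2}$ with room to spare. They then hold with $V\pm\delta W_i$ in place of $V$, for small $\delta>0$. Hence $|W|\leq CV$ near $0$. By \eqref{Hopf}, also $V\geq c|x_n|$ near $0$.

\emph{Step 3: growth.} For $z\in\Gamma$ near $0$, let $\ell(s)=\inf_{B_s(z)}V/|x_n|\geq c$. The Harnack inequality gives $V\geq c\ell(s)s-Cs^2$ on a ball of radius comparable to $s$ around $z+\frac s2e_t$. Hence the nonnegative function $V-\ell(s)|x_n|$ is at least $\frac c2\ell(s)s-Cs^2$ at the points $z+\frac s2e_t\pm\eta se_n$, for a small fixed $\eta$. Applying \eqref{Hopf} in each half ball, we get
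\begin{equation*}
\ell(s/2)\geq(1+c)\ell(s)-Cs\geq(1+c/2)\ell(s)
\end{equation*}
for small $s$. Therefore $\ell(s)\geq cs^{-\kappa}$ for some $\kappa>0$, and $V_z(s)\geq cs^{1-\kappa}$.

The errors $Ks^2$ are thus negligible at small scales. Harnack's inequality gives $V_z(2s)\asymp V_z(s)$. With \eqref{Carleson} and \eqref{Hopf} we obtain
\begin{equation}\label{TwoSided}
cV_z(s)|x_n|/s\leq V\leq CV_z(s)\quad\text{in }B_{3s}(z).
\end{equation}
Let $z(x)\in\Gamma$ be a point nearest to $x$, and put $\bar m(x)=V_{z(x)}(r)/r\geq cr^{-\kappa}$. The Harnack inequality and the two barrier estimates at the faces give $V\asymp\bar md$.

\emph{Step 4: upper bound for the Hessian.} On $\U_x^*$ we have $|\nabla'v|\leq Cr\bar m$. Let $\U^R$ be the part of $\U_x^*$ within distance $R$ of $x$. The Evans--Krylov theorem and its version at a flat boundary \cite{CC,SS} show that $u$ is $C^{2,\alpha}$ up to the faces, with
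\begin{equation*}
(R'-R)^\alpha[D^2u]_{\alpha;\,\U^R}\leq C\bigl(1+\sup_{\U^{R'}}|D^2u|\bigr),\qquad r/4\leq R<R'\leq r/2.
\end{equation*}
The equation gives $|D^2u|\leq C|D\nabla'u|$. Interpolating between $\nabla'v$ and the H\"older seminorm of its gradient, we find
\begin{equation*}
\sup_{\U^R}|D^2u|\leq\tfrac12\sup_{\U^{R'}}|D^2u|+C\,r\bar m/(R'-R).
\end{equation*}
The usual iteration in $R$ yields $|D^2v|+r^\alpha[D^2v]_\alpha\leq C\bar m$ on $\U_x$.

\emph{Step 5: lower bound for the Hessian.} On the faces, $|\partial_nV|\geq c\bar m$ because $V\asymp\bar md$. By Step 4 this persists where $d\leq\eta r$, for a small fixed $\eta$.

For the remaining region, consider the segment from $z-se_t+\eta'se_n$ to $z+se_t+\eta'se_n$. At its first end $V\leq C\eta'V_z(s)$, and at the other $V\geq cV_z(s)$. For a small fixed $\eta'$, it therefore contains a point where $v_{tt}\geq cV_z(s)/s$. By Step 4 such a bound holds on a ball of radius comparable to $s$. Since $F$ is convex, second differences of $u$ are supersolutions of $\M^-$ off $\Lambda$, and hence so is $u_{tt}$. Moreover $u_{tt}+C\geq0$ by Theorem~\ref{KnownA}. The weak Harnack inequality along chains of balls now gives
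\begin{equation}\label{Convex}
\partial_tV=v_{tt}\geq c\bar m\quad\text{where }d\geq\eta r,
\end{equation}
once $r$ is small. Thus $m\asymp\bar m$, which proves (a).

In particular $|D^2u|\asymp m$ is large. On $\U_x$, the function $u/m(x)$ solves $\F(D^2\cdot,1/m(x))=0$, and its Hessian lies in a fixed compact set of nonzero matrices. Hence (ii) and Schauder theory give (b).

The first inequality in (c) follows from \eqref{TwoSided}, evaluated at $z(x)+re_n$. On the ray $z(x)+\tau e_t$, $\tau>0$, we have $d=r\asymp\tau$, so \eqref{Convex} gives $\partial_\tau\log V\geq c/\tau$. Integrating over $r\leq\tau\leq s$ and using \eqref{TwoSided} gives the second inequality, after decreasing $\kappa$.
\end{proof}

We now fix the function spaces. Let $\hat r\asymp r$ be a regularized distance to $\Gamma$, so that $|D^k\hat r|\leq C_kr^{1-k}$. Put $\V=\hat rm$. By Proposition~\ref{Start},
\begin{equation}\label{Weight}
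cr\leq\V\leq Cr^\kappa,\qquad V\leq C\V,\qquad|D^k\V|\leq C_k\V r^{-k},
\end{equation}
and each of $r$, $m$, $\V$ is comparable to a constant on $\U_x^*$.

Let $|f|_x$ be the $C^{1/2}$ norm of $f(x+r(x)\,\cdot)$ on the rescaled set $\U_x$. Let $|f|_x^*$ be the same norm for $\U_x^*$. For small $\rho$ and a weight $\varpi$, the space $\varpi\Cs(\rho)$ consists of the functions on $\bigcup\U_x$ with $\sup|f|_x/\varpi(x)<\infty$. Here and in the following norms, $x$ ranges over $B_\rho\setminus\Lambda$. The space $\Cs(\rho)$ is a Banach algebra. Put
\begin{equation*}
Y_\eps(\rho)=\V^\eps mr^{-1}\Cs(\rho),\qquad[q]_x=r|\nabla q|_x+rm^{-1}|VD^2q|_x.
\end{equation*}
The Banach spaces $X_\eps(\rho)$ are defined by the norms
\begin{align*}
\|q\|_{X_\eps}&=\sup_x\bigl(\V^{-\eps}[q]_x+|q(x)|\bigr)\qquad(\eps>0),\\
\|q\|_{X_0}&=\sup_x\bigl([q]_x+|q(x)|/\log(1/r)\bigr).
\end{align*}
Finally, $\D(\rho)$ is the space of $\R^n$-valued maps $\phi$ with $\phi,D\phi\in\Cs(\rho)$ and $D^2\phi\in r^{-1}\Cs(\rho)$. We omit $\rho$ when it is clear, and use the same symbols for vector-valued functions.

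If $\eps>0$ and $q\in X_\eps$, then $|\nabla q|\leq Cr^{\kappa\eps-1}$. Integrating this bound shows that the trace
\begin{equation*}
\gamma q(y)=\lim_{t\downarrow g(y)}q(y,t,0)
\end{equation*}
exists, and that $q(x)$ differs from its value at $z(x)$ by $O(r^{\kappa\eps})$. It also shows that $\gamma$ is bounded from $X_\eps(\rho)$ to $C^{\kappa\eps}(\{|y|\leq\rho'\})$, where $\rho'$ is a small fixed multiple of $\rho$.

\section{The main result}\label{sec-Main}

\begin{theorem}\label{Main}
Assume (i)--(iii). The set of regular points of the free boundary is a $C^\infty$ submanifold of dimension $n-2$. In the analytic case it is real analytic.
\end{theorem}

Conditions (i)--(iii) are preserved by translations, dilations and rotations of the hyperplane. By Theorem~\ref{KnownB}, Theorem~\ref{Main} therefore follows from the next statement.

\begin{theorem}\label{Local}
Assume (i)--(iv). Then $g$ is of class $C^*$ near $0$.
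\end{theorem}

Write $M:N=\tr(MN)$. We call $L=A:D^2+b\cdot\nabla$ \emph{admissible} if $A$ is uniformly elliptic, $A\in\Cs(4\rho)$, $b\in r^{-1}\Cs(4\rho)$, and $LV=0$. Sections~\ref{sec-Green} and~\ref{sec-Extension} establish the following, for small $\rho$.

\begin{enumerate}[\quad(A)]
\item (Proposition~\ref{Green}.) For admissible $L$ there are $\eps_1>0$ and a linear operator $T$, bounded from $Y_\eps(4\rho)$ to $X_\eps(\rho)$ for $0\leq\eps<\eps_1$. It satisfies $TL(Vq)=q$ for all $q\in X_\eps(\rho)$ supported in $B_{\rho/2}$.

\item (Lemma~\ref{Quotient}.) There is $\theta\in(0,\kappa)$ such that $|D^kQ|\leq C_kr^{\theta-k}$ for $k\geq1$. Moreover $g\in C^{1,\theta}$ and $\gamma Q=-\nabla g$.

\item (Lemmas~\ref{Slide} and~\ref{Continuity}.) Let $0<\eps\leq\theta/2$ and let $\sigma$ be small. There is a continuous polynomial map $\phi:\R^{n-2}\times X_\eps\to\D$ with $\phi(0,0)=0$ and $\|\partial_p\phi(0,0)\|\leq C$, where $C$ is independent of $\sigma$. For small $a$ there are homeomorphisms $\Phi_a$ that preserve $\Lambda$ and equal the identity outside $B_\sigma$. The functions \eqref{Unknowns} satisfy
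\begin{equation*}
\Phi_a=\id+\phi(a,p_a),\qquad\gamma p_a(0)=\nabla g(0)-\nabla g(a),
\end{equation*}
and $(\psi_a,p_a)\to0$ in $X_0\times X_\eps$ as $a\to0$.

\item (Lemma~\ref{Nonlinear}.) There are admissible operators $L_1,L_2$ and, for $0<\eps\leq\theta/2$, maps $\Rem_1,\Rem_2$ of class $C^*$ from a neighborhood of $0$ in $\D\times X_0\times X_\eps$ to $Y_0$ and $Y_\eps$, respectively. They do not depend on $\sigma$ and vanish at $0$. For small $a$,
\begin{equation*}
L_1(V\psi_a)=\Rem_1(\Phi_a-\id,\psi_a,p_a),\qquad L_2(Vp_a)=\Rem_2(\Phi_a-\id,\psi_a,p_a).
\end{equation*}
The partial derivative $\partial_\psi\Rem_1(0)$ and the full derivative $D\Rem_2(0)$ are bounded operators with values in $r^\theta Y_0$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{Local}]
Let $T_1,T_2$ be the operators given by (A) for $L_1,L_2$. Fix $\eps\in(0,\theta/2]$ smaller than the number $\eps_1$ of either operator.

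Let $\tilde\zeta$ be a cut-off function at scale $\sigma$, equal to $1$ on $\overline{B_\sigma}$ and supported in $B_{2\sigma}$. We have $r\leq C\sigma$ on every $\U_x$ that meets its support. Hence multiplication by $\tilde\zeta$ is bounded from $Y_0(\rho)$ to $Y_0(4\rho)$ and from $Y_\eps(\rho)$ to $Y_\eps(4\rho)$, uniformly in $\sigma$. Since $\V\geq cr$, its norm from $r^\theta Y_0(\rho)$ to either target is $O(\sigma^{\theta/2})$.

Define $\K=(\K_1,\K_2)$ by
\begin{equation*}
\K_j(a,\psi,p)=T_j\bigl(\tilde\zeta\,\Rem_j(\phi(a,p),\psi,p)\bigr).
\end{equation*}
This is a $C^*$ map from a neighborhood of $0$ in $\R^{n-2}\times X_0\times X_\eps$ to $X_0\times X_\eps$, and $\K(0)=0$. By (C) and (D), the entries of its derivative in $(\psi,p)$ at $0$ have norms
\begin{equation*}
\begin{bmatrix}O(\sigma^{\theta/2})&O(1)\\O(\sigma^{\theta/2})&O(\sigma^{\theta/2})\end{bmatrix}.
\end{equation*}
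The square of this operator matrix has norm $O(\sigma^{\theta/2})$. Fix $\sigma$ so small that this norm is less than $1$. Then $I-D_{(\psi,p)}\K(0)$ is invertible. By the implicit function theorem, for small $a$ the equation
\begin{equation}\label{FixedPoint}
(\psi,p)=\K(a,\psi,p)
\end{equation}
has exactly one solution in a fixed neighborhood of $0$, and this solution is a $C^*$ function of $a$.

The functions $\psi_a$ and $p_a$ are supported in $\overline{B_\sigma}$. Both sides of the equations in (D) are therefore unchanged when multiplied by $\tilde\zeta$. Applying $T_1$ and $T_2$ and using (A), we see that $(\psi_a,p_a)$ solves \eqref{FixedPoint}. By (C) it tends to $0$ with $a$, so it is the solution just found. Consequently $a\mapsto p_a\in X_\eps$ is of class $C^*$, and so is $\nabla g(a)=\nabla g(0)-\gamma p_a(0)$.
\end{proof}

\section{The Green operator}\label{sec-Green}

Let $L=A:D^2+b\cdot\nabla$ be admissible. Its coefficients are locally bounded off $\Gamma$, so the maximum principle holds on open subsets of $B_{4\rho}\setminus\Lambda$ for functions continuous up to the boundary. All our barriers come from the identity
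\begin{equation}\label{Chain}
L(\Theta(V))=\Theta''(V)\,A\nabla V\cdot\nabla V,\qquad A\nabla V\cdot\nabla V\asymp m^2.
\end{equation}

We also need local estimates for quotients. Suppose that $w$ is continuous, vanishes on $\Lambda$ and solves $Lw=f$ in $\U_x^*$. Let $q=w/V$. Schauder estimates bound $w$ in $C^{2,1/2}$ up to the face. Since $V$ is smooth there and vanishes to exactly first order, they bound $q$ in $C^{1,1/2}$. They then bound $VD^2q=D^2w-2\nabla V\odot\nabla q-qD^2V$ in $C^{1/2}$, where $\odot$ is the symmetrized tensor product. In scaled form,
\begin{equation}\label{SchauderA}
|q(x)|+[q]_x\leq C\bigl(\V^{-1}\sup_{\U_x^*}|w|+rm^{-1}|f|_x^*\bigr).
\end{equation}
Applying this to $w-q(x)V$ gives
\begin{equation}\label{SchauderB}
[q]_x\leq C\bigl(\osc_{\U_x^*}q+rm^{-1}|f|_x^*\bigr).
\end{equation}

\begin{lemma}\label{Oscillation}
There is $\eps_1>0$ with the following property. Let $z\in\Gamma$ and $B_s(z)\subset B_{4\rho}$. If $Lw=0$ and $|w|\leq V$ in $B_s(z)\setminus\Lambda$, then
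\begin{equation*}
\osc_{B_{s'}(z)\setminus\Lambda}\frac wV\leq C\Bigl(\frac{V_z(s')}{V_z(s)}\Bigr)^{\eps_1},\qquad0<s'\leq s.
\end{equation*}
\end{lemma}

\begin{proof}
Rescale so that $z=0$, $s=1$ and $\sup_{B_1}V=1$. By Proposition~\ref{Start}(c), $m\geq c$ in $B_1$. We claim that if $0\leq w\leq V$, $Lw=0$, and $w\geq V/2$ at $\frac12e_t$, then $w\geq cV$ in $B_{1/4}$.

Take $\chi\in C_c^\infty(B_{1/2})$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/4}$. Put
\begin{equation*}
\Psi=(\chi-\tfrac12)V+\tfrac12V^{3/2}.
\end{equation*}
Then $\Psi\leq V$ in $B_1$, $\Psi\leq0$ on $\partial B_{1/2}$, and $\Psi\geq V/2$ in $B_{1/4}$. Since $LV=0$, $|b|\leq C/r$ and $V\leq Crm$, we have $|L(\chi V)|\leq Cm$. By \eqref{Chain},
\begin{equation*}
L\Psi\geq-Cm+c(rm)^{-1/2}m^2\geq m\,(cr^{-1/2}-C).
\end{equation*}
So $L\Psi\geq0$ where $r<\eta$, for a small fixed $\eta$. On $\overline{B_{1/2}}\cap\{r\geq\eta\}$, the Harnack inequality and \eqref{Hopf} give $w\geq cV$. The maximum principle in $(B_{1/2}\cap\{r<\eta\})\setminus\Lambda$ then gives $w\geq c\Psi$. This proves the claim.

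If $k_1\leq w/V\leq k_2$ in $B_1$, the claim applies to one of $(w-k_1V)/(k_2-k_1)$ and $(k_2V-w)/(k_2-k_1)$. The oscillation of $w/V$ thus decreases by a fixed factor from $B_1$ to $B_{1/4}$. Iterating gives the bound $C(s'/s)^{\eps_1}$. Finally, $s'/s\leq CV_z(s')/V_z(s)$ by Proposition~\ref{Start}(c).
\end{proof}

\begin{proposition}\label{Green}
There is a linear operator $T$, bounded from $Y_\eps(4\rho)$ to $X_\eps(\rho)$ for $0\leq\eps<\eps_1$, such that $L(VTf)=f$ in $B_{4\rho}\setminus\Lambda$. If $\eps>0$, then $Tf$ is bounded in $B_{4\rho}\setminus\Lambda$. If $q\in X_\eps(\rho)$ is supported in $B_{\rho/2}$, then $L(Vq)\in Y_\eps(4\rho)$ and $TL(Vq)=q$.
\end{proposition}

\begin{proof}
Exhaust $O=B_{4\rho}\setminus\Lambda$ by an increasing sequence of smooth open sets $O_k\Subset O$. Let $G_kf$ solve $Lw=f$ in $O_k$ with zero boundary values.

Suppose $\|f\|_{Y_\eps}\leq1$. Using a dyadic partition of unity in the variable $\V$, write $f=\sum_{j\geq j_0}f_j$. Here $\V\asymp2^{-j}$ on the support of $f_j$, and $|f_j|_x\leq C2^{-j\eps}m/r$ by \eqref{Weight}. Let
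\begin{equation*}
\Theta_j=2^{-j}\bigl(1-e^{-2^jV}\bigr)\leq\min\{V,2^{-j}\}.
\end{equation*}
By \eqref{Chain}, $L\Theta_j\leq0$ everywhere. On the support of $f_j$ we have $2^jV\leq C$, so $-L\Theta_j\geq c2^jm^2\geq cm/r$ there. The maximum principle gives
\begin{equation}\label{Layer}
|G_kf_j|\leq C2^{-j\eps}\min\{V,2^{-j}\}.
\end{equation}

The same bounds hold for $f^+$ and $f^-$. For these two functions the sequence of solutions is monotone in $k$. Hence $Gf=\lim_kG_kf$ exists, is linear in $f$, solves $LGf=f$, and equals $\sum_jGf_j$. Put $Tf=Gf/V$ and $q_j=Tf_j$. By \eqref{Layer}, $|q_j|\leq C2^{-j\eps}$ in $O$, so $Tf$ is bounded if $\eps>0$.

Let $x\in B_\rho\setminus\Lambda$. From \eqref{Layer} and \eqref{SchauderA},
\begin{equation}\label{Far}
|q_j(x)|+[q_j]_x\leq C2^{-j\eps}\bigl(2^j\V(x)\bigr)^{-1}.
\end{equation}
We improve this when $2^j\V(x)$ is small. Let $z=z(x)$, and let $s_j$ be the largest $s\leq2\rho$ with $V_z(s)\leq c_02^{-j}$. Then $V_z(s_j)\asymp2^{-j}$. If $c_0$ is small, Proposition~\ref{Start}(c) shows that $f_j=0$ in $B_{s_j}(z)$. When $2^j\V(x)$ is small enough, $\U_x^*\subset B_{2r}(z)\subset B_{s_j}(z)$. Lemma~\ref{Oscillation} and \eqref{SchauderB} then give
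\begin{equation}\label{Near}
[q_j]_x\leq C2^{-j\eps}\bigl(2^j\V(x)\bigr)^{\eps_1}.
\end{equation}

Sum \eqref{Near} over the $j$ for which $2^j\V(x)$ is small, and \eqref{Far} over the others. Since $0\leq\eps<\eps_1$, both sums are geometric, and we get $[Tf]_x\leq C\V(x)^\eps$. If $\eps=0$, we also have
\begin{equation*}
|Tf(x)|\leq C\sum_j\min\{1,(2^j\V(x))^{-1}\}\leq C\log(1/r).
\end{equation*}
This proves that $T$ is bounded.

Finally, $LV=0$ gives
\begin{equation}\label{Doob}
L(Vq)=A:(VD^2q+2\nabla V\odot\nabla q)+Vb\cdot\nabla q,
\end{equation}
which lies in $Y_\eps$ when $q\in X_\eps$. If $q$ is supported in $B_{\rho/2}$, then $Vq$ tends to $0$ at $\partial O$, because $V\log(1/r)\to0$ at $\Lambda$. By the maximum principle, $|Vq-G_kL(Vq)|\leq\sup_{\partial O_k}|Vq|\to0$.
\end{proof}

From now on $A=DF(D^2u)$. By (ii) and Proposition~\ref{Start}(b), $|D^kA|\leq C_kr^{-k}$. Differentiating the equation in tangential directions gives
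\begin{equation}\label{Linearized}
A:D^2V=-A:D^2\varphi_t,\qquad A:D^2W_i=-A:D^2\varphi_{y_i}.
\end{equation}
Define
\begin{equation*}
L_2=A:D^2+b_2\cdot\nabla,\qquad b_2=-m^{-2}(A:D^2V)\nabla V\in m^{-1}\Cs.
\end{equation*}
Then $L_2V=0$, so $L_2$ is admissible.

\begin{lemma}\label{Quotient}
There is $\theta\in(0,\kappa)$ such that $|D^kQ|\leq C_kr^{\theta-k}$ near $0$ for all $k\geq1$. Moreover $g\in C^{1,\theta}$ near $0$, and $\gamma Q=-\nabla g$.
\end{lemma}

\begin{proof}
Let $T$ be the operator of Proposition~\ref{Green} for $L_2$, and fix $0<\eps<\min\{\eps_1,1\}$. By \eqref{Linearized}, $f=L_2W_i\in\Cs\subset Y_\eps$. The function $W_i-VTf$ is annihilated by $L_2$ and bounded by $CV$. Lemma~\ref{Oscillation}, \eqref{SchauderB} and Proposition~\ref{Green} show that $Q\in X_\eps$. Hence $|\nabla Q|\leq Cr^{\theta-1}$ with $\theta=\kappa\eps$.

On $\U_x^*$ the function $W_i-Q_i(x)V$ is bounded by $Cr^\theta\V$. Apply higher order Schauder estimates to it, using \eqref{Linearized} and $r^2\leq Cr^\theta\V$. Dividing by $V$ gives the bounds on $D^kQ$.

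Since $V>0$ on $B_1'\setminus\Lambda$ near $0$, the level sets $\{v=\delta,\ x_n=0\}$ are graphs $t=g_\delta(y)$ for small $\delta>0$. They satisfy $\nabla g_\delta=-Q(y,g_\delta(y),0)$. As $\delta\to0$, $g_\delta\to g$ and $\nabla g_\delta\to-\gamma Q$ uniformly. Hence $\nabla g=-\gamma Q\in C^\theta$.
\end{proof}

We now decrease $\rho$ so that Lemma~\ref{Quotient} holds in $B_{8\rho}$.

\section{The extension operator}\label{sec-Extension}

Fix $0<\eps\leq\theta/2$ and let $\sigma\ll\rho'$. Let $\zeta$ be a cut-off function at scale $\sigma$, equal to $1$ on $B_{\sigma/2}$ and supported in $B_\sigma$. Let $\sigma'$ be a small fixed multiple of $\sigma$, such that the part of $\Gamma$ over $\{|y|\leq\sigma'\}$ lies in $B_{\sigma/2}$. Fix $y_0$ with $|y_0|=\sigma'$, and a mollifier $\vartheta$ on $\R^{n-2}$.

For a Lipschitz function $f$ on $\R^{n-2}$ with $f(y_0)=0$, define
\begin{equation*}
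\Ext f(x)=\zeta(x)\int f\bigl(y+\hat r(x)y'\bigr)\,\vartheta(y')\,dy'.
\end{equation*}
As in \cite{KM}, frequencies above $1/r$ are suppressed at distance $r$ from the edge. Differentiating the mollifier, and using that $|f|\leq C\sigma\|\nabla f\|_\infty$ on the region of integration, we get
\begin{equation}\label{ExtBounds}
|\Ext f|\leq C\|\nabla f\|_\infty,\qquad|D^k\Ext f|\leq C_k\|\nabla f\|_\infty\,r^{1-k}\quad(k\geq1),
\end{equation}
with constants independent of $\sigma$. If $f$ is supported in $\{|y|\leq\sigma'\}$, then $\Ext f=f(y)$ on $\Gamma$.

Choose $\chi\in C_c^\infty(\{|y|<\sigma'\})$ with $\chi(0)=1$. For small $a\in\R^{n-2}$ put
\begin{equation*}
h_a(y)=g(y+a\chi(y))-g(y),\qquad\Phi_a=\id+\bigl(a\,\Ext\chi,\ \Ext h_a,\ 0\bigr).
\end{equation*}

\begin{lemma}\label{Slide}
For small $a$, $\Phi_a$ is a bi-Lipschitz homeomorphism that preserves $x_n$, $\Gamma$ and $\Lambda$, and equals the identity outside $B_\sigma$. We have $\gamma p_a(0)=\nabla g(0)-\nabla g(a)$. There is a continuous polynomial map $\phi:\R^{n-2}\times X_\eps\to\D$ such that $\Phi_a=\id+\phi(a,p_a)$, $\phi(0,0)=0$, and $\|\partial_p\phi(0,0)\|\leq C$ uniformly in $\sigma$.
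\end{lemma}

\begin{proof}
Since $g\in C^1$, $\nabla h_a\to0$ uniformly as $a\to0$. By \eqref{ExtBounds},
\begin{equation}\label{PhiSmall}
\sup r^{k-1}|D^k(\Phi_a-\id)|\to0\quad\text{as }a\to0,\qquad k\geq1.
\end{equation}
So $\Phi_a$ is a bi-Lipschitz homeomorphism. It sends the point of $\Gamma$ over $y$ to the point of $\Gamma$ over $y+a\chi(y)$. It preserves the hyperplane and is the identity outside $B_\sigma$, so it preserves $\Lambda$.

By Lemma~\ref{Quotient}, $\gamma p_a(y)=\nabla g(y)-\nabla g(y+a\chi(y))$. This gives the formula for $\gamma p_a(0)$. It also gives
\begin{equation}\label{Slope}
\nabla h_a=-\gamma p_a+\bigl(a\cdot(\nabla g-\gamma p_a)\bigr)\nabla\chi.
\end{equation}

Let $E$ be the fundamental solution of the Laplacian on $\R^{n-2}$. Let $\zeta_0$ be a fixed cut-off function, supported in $\{|y|<\rho'\}$ and equal to $1$ on $\{|y|\leq\rho'/2\}$. For a vector field $\xi$, let $\mathcal I\xi$ be the function $\sum_i\partial_iE*(\zeta_0\xi_i)$ minus its value at $y_0$. By the classical potential estimates \cite[Chapter 4]{GT}, $\|\nabla\mathcal I\xi\|_\infty\leq C\|\xi\|_{C^{\kappa\eps}}$. Since $h_a$ is supported in $\{|y|<\sigma'\}$, we have $\mathcal I\nabla h_a=h_a$. By \eqref{Slope}, the map
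\begin{equation*}
\phi(a,p)=\Bigl(a\,\Ext\chi,\ \Ext\,\mathcal I\bigl[-\gamma p+(a\cdot(\nabla g-\gamma p))\nabla\chi\bigr],\ 0\Bigr)
\end{equation*}
has all the stated properties.
\end{proof}

Next we express the coefficient $A$ in terms of tangential derivatives alone. For an $(n-1)\times n$ matrix $P$, let $P^\sharp$ be the symmetric matrix with entries $\frac12(P_{ij}+P_{ji})$ for $i,j<n$, with entries $P_{in}$ in the last row and column, and with $P^\sharp_{nn}=0$. By ellipticity, for $\omega\geq0$ the equation $\F(P^\sharp+\tau e_n\otimes e_n,\omega)=0$ has exactly one solution $\tau$, and $|\tau|\leq C|P^\sharp|$. Put
\begin{equation*}
\A(P,\omega)=\partial_M\F(P^\sharp+\tau e_n\otimes e_n,\omega).
\end{equation*}
By (ii) and the implicit function theorem, $\A$ extends to a $C^*$ function on a neighborhood of $\{(P,0):P^\sharp\neq0\}$. For $\omega\geq0$ it is uniformly elliptic and homogeneous of degree zero in $(P,\omega)$. With $\q=(Q,1)$ we have $\nabla'v=V\q$, and therefore
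\begin{equation}\label{Coefficient}
A=\A(P_0,1),\qquad P_0=D\nabla'u=\q\otimes\nabla V+VD\q+D\nabla'\varphi.
\end{equation}
Here $|P_0^\sharp|\asymp|P_0|\asymp m$ and $VD\q\in r^\theta m\Cs$.

\begin{lemma}\label{Blowup}
Let $z_k\in\Gamma\cap B_\rho$, $z_k\to z$ and $s_k\to0$. The functions $V(z_k+s_k\,\cdot)/V_{z_k}(s_k)$ converge to a limit that depends only on $z$. The convergence is smooth up to the faces on compact sets away from the limiting edge.
\end{lemma}

\begin{proof}
Let $\xi=\nabla g$ at $z$. The rescaled contact sets converge to the half hyperplane $\{x_n=0,\ t\leq\xi\cdot y\}$. By Proposition~\ref{Start}, a subsequence of the rescaled functions converges in the stated sense. The limit $\hat V$ is continuous by part (c) of that proposition. It satisfies
\begin{equation}\label{LimitBounds}
\hat V(e_t)=1,\qquad\hat V\asymp|\nabla\hat V|\,d,\qquad|D^2\hat V|\leq C|\nabla\hat V|/r,
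\end{equation}
where $d$ and $r$ now refer to the half hyperplane.

From $\nabla_yV=\partial_t(QV)$ and Lemma~\ref{Quotient} we get $\nabla_y\hat V=-\xi\,\partial_t\hat V$. So $\hat V$ is a function of the two variables $(t-\xi\cdot y,x_n)$, positive off a half line. Passing to the limit in \eqref{Linearized} and \eqref{Coefficient} gives
\begin{equation*}
\A\bigl((-\xi,1)\otimes\nabla\hat V,0\bigr):D^2\hat V=0.
\end{equation*}
In the two variables this reads $\hat A(\nabla\hat V):D^2\hat V=0$. The matrix $\hat A$ depends only on $z$. It is uniformly elliptic, homogeneous of degree zero, and smooth off the origin. In particular $|\hat A(\eta)-\hat A(\eta')|\leq C|\eta-\eta'|/|\eta'|$.

Let $\hat V_1,\hat V_2$ be two such limits. For $k>0$, the function $w=\hat V_1-k\hat V_2$ satisfies
\begin{equation*}
|\hat A(\nabla\hat V_1):D^2w|=k\bigl|(\hat A(\nabla\hat V_1)-\hat A(k\nabla\hat V_2)):D^2\hat V_2\bigr|\leq C|\nabla w|/r.
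\end{equation*}
Thus $w$ solves a linear uniformly elliptic equation with drift $O(1/r)$ in the slit plane, with constants independent of $k$.

Let $k_-(R)$ and $k_+(R)$ be the infimum and supremum of $\hat V_1/\hat V_2$ over the slit disk of radius $R$. By the maximum principle, they equal the infimum and supremum over its boundary circle. On that circle $\hat V_j\asymp\hat V_j(Re_t)\,d/R$, by \eqref{LimitBounds}. Hence $k_+(R)\leq Ck_-(R)\leq Ck_-(1)$ for $R\geq1$.

Apply the Harnack inequality and \eqref{Hopf} near the circle of radius $R$ to $\hat V_1-k_-(2R)\hat V_2$ or to $k_+(2R)\hat V_2-\hat V_1$, whichever is larger at $Re_t$. This gives
\begin{equation*}
k_+(R)-k_-(R)\leq(1-c)\bigl(k_+(2R)-k_-(2R)\bigr).
\end{equation*}
Since $k_+$ is bounded, iteration shows that $k_+=k_-$. By the normalization, $\hat V_1=\hat V_2$.
\end{proof}

\begin{lemma}\label{Continuity}
As $a\to0$, $\psi_a\to0$ in $X_0$ and $p_a\to0$ in $X_\eps$.
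\end{lemma}

\begin{proof}
On sets where $r$ is bounded below, $\psi_a$ and $p_a$ tend to $0$ smoothly up to the faces. For $\psi_a$ this holds because $V\circ\Phi_a\to V$ smoothly there, and both functions vanish to first order on the faces.

By Lemma~\ref{Quotient} and \eqref{PhiSmall}, $[p_a]_x\leq Cr^\theta\leq Cr^{\theta/2}\V^\eps$ uniformly in $a$. Hence $\sup_x\V^{-\eps}[p_a]_x\to0$.

Suppose that $[\psi_{a_k}]_{x_k}\geq c>0$ for some sequence $a_k\to0$. Then $s_k=r(x_k)\to0$. Passing to a subsequence, the points $z_k=z(x_k)$ and $z_k'=\Phi_{a_k}(z_k)$ of $\Gamma$ converge to the same limit. By \eqref{PhiSmall}, the maps $(\Phi_{a_k}(z_k+s_k\,\cdot)-z_k')/s_k$ tend to the identity, smoothly away from the edge. By Lemma~\ref{Blowup}, the functions
\begin{equation*}
\frac{V(z_k+s_k\,\cdot)}{V_{z_k}(s_k)}\qquad\text{and}\qquad\frac{V\circ\Phi_{a_k}(z_k+s_k\,\cdot)}{V_{z_k'}(s_k)}
\end{equation*}
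have the same limit. Their ratio therefore tends to $1$ smoothly up to the faces, away from the edge. This gives $[\psi_{a_k}]_{x_k}\to0$, a contradiction. So $\sup_x[\psi_a]_x\to0$.

Both functions vanish outside $B_\sigma$. Integrate their gradients along the ray from $x$ that is parallel to $e_n$ and leads away from the hyperplane. At distance $\tau$ along this ray, $r\asymp r(x)+\tau$. Hence $\sup|p_a|\to0$ and $\sup|\psi_a|/\log(1/r)\to0$.
\end{proof}

It remains to write down the equations satisfied by $(\psi_a,p_a)$. For small $(\phi,\psi,p)\in\D\times X_0\times X_\eps$, let $\Phi=\id+\phi$, and define
\begin{equation*}
\nabla_\phi=(D\Phi)^{-T}\nabla,\qquad D^2_\phi=\nabla_\phi\nabla_\phi.
\end{equation*}
Thus $\nabla_\phi(f\circ\Phi)=(\nabla f)\circ\Phi$. Put $q=Q+p$, $\tilde\q=(q,1)$, and
\begin{align*}
\xi&=\nabla_\phi V+V\nabla_\phi\psi,\\
H&=D^2_\phi V+2\nabla_\phi V\odot\nabla_\phi\psi+VD^2_\phi\psi+V\nabla_\phi\psi\otimes\nabla_\phi\psi,\\
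P&=\tilde\q\otimes\xi+V\nabla_\phi\tilde\q+e^{-\psi}(D\nabla'\varphi)\circ\Phi,\\
\tilde A&=\A(P/m,\,e^{-\psi}/m).
\end{align*}
Note that $\xi=e^{-\psi}\nabla_\phi(e^\psi V)$ and $H=e^{-\psi}D^2_\phi(e^\psi V)$. Define $\N_1$ and $\N_2=(\N_{2,i})_{i\leq n-2}$ by
\begin{align*}
\N_1&=\tilde A:\bigl(H+e^{-\psi}(D^2\varphi_t)\circ\Phi\bigr),\\
\N_{2,i}&=\tilde A:\Bigl(VD^2_\phi q_i+2\xi\odot\nabla_\phi q_i+e^{-\psi}\bigl[(D^2\varphi_{y_i})\circ\Phi-q_i(D^2\varphi_t)\circ\Phi\bigr]\Bigr).
\end{align*}

\begin{lemma}\label{Nonlinear}
There is an admissible operator $L_1$ such that
\begin{equation*}
\Rem_1=L_1(V\psi)-\N_1,\qquad\Rem_2=L_2(Vp)-\N_2
\end{equation*}
have the properties stated in (D) of Section~\ref{sec-Main}.
\end{lemma}

\begin{proof}
\emph{The equations.} Let $(\phi,\psi,p)=(\Phi_a-\id,\psi_a,p_a)$. Then $e^\psi V\tilde\q=(\nabla'v)\circ\Phi_a$, so $e^\psi P=P_0\circ\Phi_a$. By homogeneity, $\tilde A=A\circ\Phi_a$. Hence $e^\psi\N_1=0$ is the first equation in \eqref{Linearized} composed with $\Phi_a$. Likewise $e^\psi\N_{2,i}=0$ is the second equation minus $q_i$ times the first. Taking $a=0$ shows that $\N_1$ and $\N_2$ vanish at $0$.

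\emph{Regularity of the maps.} The map $\phi\mapsto(D\Phi)^{-1}\in\Cs$ is analytic near $0$. The expressions
\begin{equation*}
\xi\in m\Cs,\qquad V\nabla_\phi\tilde\q\in m\Cs,\qquad H\in Y_0,\qquad VD^2_\phi q_i+2\xi\odot\nabla_\phi q_i\in Y_\eps
\end{equation*}
are polynomials in $(D\Phi)^{-1}$, $D^2\phi$ and the derivatives of $\psi$ and $p$. By the definition of the norms, and since $Q\in X_\eps$, they are analytic with values in the spaces shown.

The undifferentiated $\psi$ enters only through $e^{-\psi}$. We have
\begin{equation*}
|\psi|_x\leq C\|\psi\|_{X_0}\log(1/r),\qquad\log^k(1/r)\leq k!\,(2/\kappa)^kr^{-\kappa/2}.
\end{equation*}
So the exponential series defines an analytic map $\psi\mapsto e^{-\psi}\in r^{-\kappa/2}\Cs$ near $0$. This space is contained in $m\Cs$ and in $Y_\eps$, because $m\geq cr^{-\kappa}$.

Composition with a $C^*$ function is a $C^*$ map on the algebra $\Cs$, near any element whose range has compact closure in the domain of that function. This applies to the derivatives of $\varphi$. It also applies to $\A$, because $|P_0^\sharp|\asymp|P_0|\asymp m$ and $1/m$ is small when $\rho$ is small. Hence $\N_1$ and $\N_2$ are of class $C^*$, with values in $Y_0$ and $Y_\eps$.

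\emph{The derivative of $\N_1$ in $\psi$.} Let $\A_P$ and $\A_\omega$ be the derivatives of $\A$ at $(P_0,1)$. They belong to $m^{-1}\Cs$. Define $b_0\in r^{-1}\Cs$ and $c_0\in r^{-1}\Cs$ by
\begin{align*}
b_0\cdot\eta&=\A_P[\q\otimes\eta]:D^2u_t\qquad(\eta\in\R^n),\\
c_0&=-A:D^2\varphi_t-\bigl(\A_P[D\nabla'\varphi]+\A_\omega\bigr):D^2u_t.
\end{align*}
Differentiating $\N_1$ gives
\begin{equation*}
\partial_\psi\N_1(0)\psi=A:(VD^2\psi+2\nabla V\odot\nabla\psi)+Vb_0\cdot\nabla\psi+c_0\psi.
\end{equation*}
Euler's identity $\A_P[P_0]+\A_\omega=0$ and \eqref{Coefficient} give
\begin{equation*}
\A_P[\q\otimes\nabla V]=-\A_P[VD\q+D\nabla'\varphi]-\A_\omega\in r^\theta\Cs.
\end{equation*}
Together with \eqref{Linearized}, this shows that
\begin{equation*}
e_0=A:D^2V+b_0\cdot\nabla V\in r^\theta Y_0.
\end{equation*}
Put $b_1=b_0-m^{-2}e_0\nabla V$ and $L_1=A:D^2+b_1\cdot\nabla$. Then $L_1V=0$, so $L_1$ is admissible, and $b_1-b_0\in r^{\theta-1}\Cs$. By \eqref{Doob},
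\begin{equation*}
\partial_\psi\Rem_1(0)\psi=V(b_1-b_0)\cdot\nabla\psi-c_0\psi.
\end{equation*}
This is bounded from $X_0$ to $r^\theta Y_0$. For the last term we use $m^{-1}\log(1/r)\leq Cr^\theta$, which holds since $\theta<\kappa$.

\emph{The derivative of $\N_2$.} By \eqref{Doob},
\begin{equation*}
L_2(Vp_i)=A:(VD^2p_i+2\nabla V\odot\nabla p_i)+Vb_2\cdot\nabla p_i.
\end{equation*}
The last term lies in $\Cs\subset r^\theta Y_0$. The first term is the part of $D\N_{2,i}(0)$ obtained by varying $q_i$ inside $VD^2_\phi q_i+2\xi\odot\nabla_\phi q_i$, so it cancels in $D\Rem_2(0)$.

Every remaining term is of one of two kinds. It may contain a first or second derivative of $Q$ in place of the corresponding derivative of $p$, and then it lies in $r^\theta Y_0$ by Lemma~\ref{Quotient}. Otherwise it comes from the bracket containing $\varphi$, and then it lies in $\log(1/r)\,\Cs\subset r^\theta Y_0$. Hence $D\Rem_2(0)$ is bounded with values in $r^\theta Y_0$.
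\end{proof}

\end{document}
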